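# Online dependent rounding at the square-root rate, and online edge coloring with Δ + Õ(√Δ) colors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how much is lost when a fractional matching is rounded online. Suppose all edge values are at most ε. For bipartite graphs with one-sided arrivals we show that the optimal loss is Θ(√ε). For general graphs with adversarial edge arrivals we show that it is O(√ε log(1/ε)). As a consequence, graphs of maximum degree Δ ≥ log² n can be edge-colored online with Δ + O(√Δ log Δ) colors. The previous additive term was about Δ^{3/4}, and Ω(√Δ) is necessary. For unrestricted bipartite fractional matchings we raise the rounding ratio from 0.68 to 0.74. No proof uses a computer.

## 1. Introduction

A fractional matching $x$ of a finite simple graph is fixed in advance and revealed online. We consider two models.

* **One-sided arrivals.** The graph is bipartite. At step $t$, an online vertex $t$ arrives with its values $x_{it}$ to the offline vertices $i$.
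* **Edge arrivals.** The graph is arbitrary. Edges $e$ arrive one at a time with their values $x_e$.

The algorithm decides irrevocably, on arrival, which edges join a matching $M$. It has *ratio* $\alpha$ if $\Pr[e\in M]\ge\alpha x_e$ for every edge $e$. We call $x$ *ε-spread* if $x_e\le\varepsilon$ for all $e$. The parameter $\varepsilon$, the number of vertices $n$ and, for coloring, the maximum degree $\Delta$ are known to the algorithm.

### Previous results

*Unrestricted $x$.* For one-sided arrivals, Naor, Srinivasan and Wajc [NSW] obtained ratio $0.652$ and proved an upper bound of $2\sqrt2-2\approx0.828$. Harris, Li, Raju and Valieva [HLRV] obtained $0.68$ using their Dirichlet mechanism and a computer-assisted analysis.

*Spread $x$.* For one-sided arrivals, ratio $1-O((\varepsilon\log\frac1\varepsilon)^{1/3})$ is known [CW, CPW]. For edge arrivals, Blikstad, Svensson, Vintan and Wajc [BSVW2] obtained $1-O(\varepsilon^{1/4}\log^{1/2}\frac1\varepsilon)$.

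Cohen and Wajc [CW] gave a $(1-O(\sqrt{\log d/d}))$-competitive algorithm for online matching in $d$-regular bipartite graphs with one-sided arrivals. They also proved that no randomized algorithm beats $1-\Omega(1/\sqrt d)$ there. Taking $x_e=1/d$ shows that a loss of $\Omega(\sqrt\varepsilon)$ is unavoidable in both models.

*Edge coloring.* Bar-Noy, Motwani and Naor [BMN] conjectured that $(1+o(1))\Delta$ colors suffice online when $\Delta=\omega(\log n)$. This was proved for edge arrivals in [BSVW2], with
$$\Delta+O(\Delta^{3/4}\log^{1/2}\Delta+\Delta^{2/3}\log^{1/3}n)$$
colors. For one-sided arrivals, $\Delta+O(\Delta^{2/3}\log^{1/3}n)$ colors suffice [BSVW1]. Sampling a random color class turns the impossibility result of [CW] into a lower bound of $\Delta+\Omega(\sqrt\Delta)$ colors in both models.

### New results

**Theorem 1.** For $\varepsilon\le1/2$, ε-spread fractional matchings can be rounded online with ratio

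* (a) $1-O(\sqrt\varepsilon)$ under one-sided arrivals;
* (b) $1-O(\sqrt\varepsilon\log\frac1\varepsilon)$ under edge arrivals in general graphs.

Part (a) is optimal up to the constant. It also shows that the optimal competitive ratio in $d$-regular bipartite graphs is $1-\Theta(1/\sqrt d)$, closing the gap in [CW].

**Theorem 2.** Let $R=\log n\cdot\log(2+\Delta/\log n)$. There are randomized polynomial-time online algorithms that, with probability $1-O(n^{-3})$, edge-color a simple graph with

* (a) $\Delta+O(\sqrt\Delta+R)$ colors under one-sided arrivals;
* (b) $\Delta+O(\sqrt\Delta\log\Delta+R)$ colors under edge arrivals in general graphs.

Both bounds are $\Delta+O(\sqrt\Delta\log n)$ for every $\Delta$. When $\Delta\ge\log^3n$, the additive term in (a) is optimal and the one in (b) is optimal up to the factor $\log\Delta$.

**Theorem 3.** Under one-sided arrivals, arbitrary fractional matchings can be rounded with ratio $0.74$. For every fixed $\zeta>0$, ratio $0.74-\zeta$ is achievable in polynomial time.

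**Theorem 4.** For every fixed $\zeta>0$, edge-weighted online Bayesian bipartite matching has a polynomial-time $(0.7-\zeta)$-approximation of the optimal online policy.

The previous ratio for this last problem was $0.678$ [BDPSW]. We do not determine the optimal constant in Theorem 3, or whether the factor $\log\Delta$ in Theorem 2(b) is necessary.

### Ideas and credit

We use the execution-dependent weights of [BSVW2], in which a surviving vertex is weighted by the inverse of its observed survival probability. These weights are martingales. The difficulty is that nearly exhausted vertices have very noisy weights, and this noise accumulates at their neighbors.

Our main new idea is an asymmetric feedback rule. On each edge, the endpoint with more remaining capacity adjusts the matching probability to cancel its accumulated noise. The other endpoint always pays for the largest possible adjustment, so the adjustment is not passed on to it. It can afford this because it has little capacity left on which to overpay.

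Marking up late edges comes from [NSW]. Discarding vertices, and estimating $\mathbb E\min(1,\cdot)$ through a variance, appear in [BDPSW]. Coloring by peeling off matchings is due to [CPW]; we need a sharper version of that reduction.

## 2. Survival weights

Let $y_v(t)$ be $1$ minus the total value revealed at $v$ before step $t$. We call it the *remaining capacity* of $v$.

All our rounding algorithms have the following form. Every vertex (under one-sided arrivals, every offline vertex) starts *alive*, with *budget* $Q_v(1)=1$. At step $t$, the algorithm fixes *charges* $0\le q_v(t)<Q_v(t)$ as functions of the past, and sets
$$Q_v(t+1)=Q_v(t)-q_v(t).$$
It then kills a random set of alive vertices, which contains each alive $v$ with conditional probability $q_v(t)/Q_v(t)$. A vertex can be matched only in the step in which it is killed, but it may be killed without being matched. Dead vertices may still be charged.

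Define
$$Z_v(t)=\frac{\mathbf 1[v\text{ is alive before step }t]}{Q_v(t)},\qquad k_v(t)=q_v(t)Z_v(t).$$
Let $K_v(t)$ indicate that $v$ is killed at step $t$. Its conditional mean is $k_v(t)$, and
$$Z_v(t+1)-Z_v(t)=\frac{k_v(t)-K_v(t)}{Q_v(t+1)}.\tag{1}$$

**Lemma 5.** Let $u\ne v$.

* (a) $Z_v$ is a martingale with mean $1$.
* (b) If no step can kill both $u$ and $v$, then $\mathbb E[Z_u(t)Z_v(t)]\le1$.
* (c) If no step before $t$ charges both $u$ and $v$, then $\mathbb E[Z_u(t)Z_v(t)]=1$.

*Proof.* Part (a) follows from (1). In (b), a step multiplies $Z_uZ_v$, in conditional expectation, by
$$\frac{1-k_u-k_v}{(1-k_u)(1-k_v)}\le1.$$
In (c), each step leaves one of the two factors unchanged. ∎

The next lemma gives concentration however the charges are chosen.

**Lemma 6.** Suppose each step kills at most two vertices, and $q_v(t)\le Q_v(t)/2$ always. Let $c_v(t)$ be deterministic reals, and put $C_v=\sum_t|c_v(t)|$. Suppose deterministic numbers $\eta_v\le1/64$ satisfy
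$$\sum_{s\ge t}|c_v(s)|\le\eta_vQ_v(t)$$
for all $t$, in every execution. Then
$$\mathbb E\exp\Big(\sum_{v,t}c_v(t)(Z_v(t)-1)\Big)\le\exp\Big(64\sum_v\eta_vC_v\Big).$$

*Proof.* Put $m_v(r)=\min(\eta_v,C_v/r)$ and $\Gamma_v(Q)=\int_0^Qm_v(r)^2\,dr$. Then
$$\Gamma_v(Q)\le\min(\eta_v^2Q,\;2\eta_vC_v)\le2\eta_vQ\,m_v(Q).\tag2$$
Define
$$T_v(t)=\sum_{s\ge t}c_v(s)+32\,\Gamma_v(Q_v(t)),\qquad
\Phi_t=\sum_v\Big(\sum_{s<t}c_v(s)Z_v(s)+T_v(t)Z_v(t)\Big).$$
We show that $e^{\Phi_t}$ is a supermartingale.

Condition on the past before step $t$, and write $Q_v'=Q_v(t+1)$. The numbers $w_v=T_v(t+1)/Q'_v$ are then fixed. Let $Y=\sum_vw_vK_v(t)$. By (1),
$$\Phi_{t+1}-\Phi_t=\mathbb EY-Y-32\sum_vZ_v\big(\Gamma_v(Q_v)-\Gamma_v(Q_v')\big).\tag3$$

The hypothesis and (2) give $|w_v|\le(1+64\eta_v)m_v(Q'_v)\le2m_v(Q_v')$. Since $Q_v\le2Q_v'$, we have $|w_v|\le4m_v(r)$ for all $r\in[Q_v',Q_v]$. Hence
$$k_vw_v^2=Z_vq_vw_v^2\le16Z_v\big(\Gamma_v(Q_v)-\Gamma_v(Q_v')\big).$$

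At most two vertices are killed, so $|Y|\le1$ and $\mathbb EY^2\le2\sum_vk_vw_v^2$. The inequality $e^{-Y}\le1-Y+Y^2$ gives $\mathbb Ee^{\mathbb EY-Y}\le e^{\mathbb EY^2}$. With (3), this yields $\mathbb Ee^{\Phi_{t+1}-\Phi_t}\le1$.

Initially $\Phi_1\le\sum_{v,t}c_v(t)+64\sum_v\eta_vC_v$, by (2). After the last step, $\Phi\ge\sum_{v,t}c_v(t)Z_v(t)$. The lemma follows. ∎

## 3. Edge arrivals in general graphs

Write $x(v)=\sum_{e\ni v}x_e$. We first prove a guarantee for vertices. Section 4 turns it into a guarantee for edges.

**Proposition 7.** Under edge arrivals, an ε-spread fractional matching can be rounded so that every vertex $v$ is matched with probability at least $x(v)-O(\sqrt\varepsilon\,(1+\ln\frac1\varepsilon))$.

Set
$$\sigma=\sqrt\varepsilon,\qquad L=\ln(1/\varepsilon),\qquad B=2600\,\sigma L,\qquad\delta=8B.$$
We may assume that $\varepsilon$ is below a small absolute constant, since otherwise the claim is trivial. Multiply $x$ by $1-\delta$. This costs each vertex at most $\delta$ and ensures that $y_v\ge\delta$ at all times.

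### The algorithm

Each vertex $v$ keeps a *balance* $H_v$, initially $0$. When an edge $e$ arrives, name its endpoints $u,w$ so that $y_u\ge y_w$, breaking ties in a fixed way. We say that $u$ *leads* $e$ and $w$ *follows* it. Put $y_e=y_w$ and $\rho_e=\sigma/y_e\le1$. These roles and numbers depend only on the input.

1. Compute the nominal charges
$$\hat q_w=x_e(1+\rho_e)Z_u,\qquad
\hat q_u=\begin{cases}x_e(1-\rho_e)Z_w&\text{if }H_u>0,\\ x_e(1+\rho_e)Z_w&\text{if }H_u\le0.\end{cases}$$
2. Add $\hat q_u-x_e$ to $H_u$.
3. For each $v\in\{u,w\}$, set $q_v=\hat q_v$ if $Q_v-\hat q_v\ge y_v/2$. Otherwise set $q_v=0$, and say that $v$ *balks*.
4. Draw one uniform $\xi\in[0,1]$, and kill each $v\in\{u,w\}$ with $\xi<q_vZ_v$. If both endpoints are killed in this step, add $e$ to $M$.

Step 3 maintains $Q_v\ge y_v/2$. Hence $Z_v\le2/\delta$, $\hat q_v\le4x_e/\delta$, and $q_v/Q_v\le8\varepsilon/\delta^2\le1/2$. So the algorithm is well defined and Lemma 6 applies.

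### Balances stay small

**Lemma 8.** For each vertex $v$, with probability at least $1-\varepsilon^2$, we have $|H_v|\le2B$ at all times and $v$ never balks.

*Proof.* For an edge $e$ at $v$, let $Z_e$ be the weight of its other endpoint just before $e$ arrives. We claim that, for any fixed set $I$ of edges at $v$ and fixed reals $|a_e|\le2$,
$$\Pr\Big[\sum_{e\in I}a_ex_e(Z_e-1)>\sum_{e\in I}x_e\rho_e+2560\,\sigma L\Big]\le\varepsilon^5.\tag4$$

Let $\theta=1/(512\sigma)$, and apply Lemma 6 with coefficient $\theta a_ex_e$ on $Z_e$. The other endpoints are distinct, because the graph is simple. Each has budget at least $y_e/2$ until $e$ arrives, so we may take $\eta=4\theta x_e/y_e\le1/64$ for it. The exponent in the bound of Lemma 6 is then at most
$$\sum_{e\in I}512\,\theta^2\varepsilon\,\frac{x_e}{y_e}=\theta\sum_{e\in I}x_e\rho_e.$$
Markov's inequality gives (4).

On the edges that $v$ follows, $y_e$ is the remaining capacity of $v$ itself. Therefore
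$$\sum_{e\text{ followed by }v}x_e\rho_e\le\sigma\ln(1/\delta)\le\sigma L.\tag5$$

List the edges led by $v$ in order of arrival, and separately list the edges followed by $v$. We claim that, with probability at least $1-\varepsilon^2$,
$$\sum_{e\in I}x_e\big((1-\rho_e)Z_e-1\big)\le B,\qquad
\sum_{e\in I}x_e\big(1-(1+\rho_e)Z_e\big)\le B\tag6$$
for every interval $I$ of the first list, and
$$\sum_{e\in I}x_e\big((1+\rho_e)Z_e-1\big)\le B\tag7$$
for every interval $I$ of the second list.

For one fixed interval, apply (4) with $a_e=1-\rho_e$, $a_e=-(1+\rho_e)$ and $a_e=1+\rho_e$, respectively. Using (5) in the third case, each sum is at most $2562\,\sigma L$ except with probability $\varepsilon^5$.

To cover all intervals, cut each list into consecutive chunks of total value in $[\varepsilon,2\varepsilon)$, the last possibly lighter. Each list has at most $\varepsilon^{-2}$ intervals made of whole chunks, so the union bound costs $3\varepsilon^3\le\varepsilon^2$. Any interval consists of whole chunks and further edges of total value at most $4\varepsilon$. Those edges contribute at most $16\varepsilon/\delta\le\sigma$. This proves the claim.

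Now assume (6) and (7). Suppose $H_v>0$ at some time, and go back to the last time it was nonpositive. The next update raised it by at most $4\varepsilon/\delta\le B$. All later updates used the factor $1-\rho_e$, so by (6) they sum to at most $B$. Thus $H_v\le2B$. The second inequality in (6) gives $H_v\ge-2B$ in the same way.

Together with (7), this shows that the total nominal charge to $v$ never exceeds the value revealed at $v$ by more than $3B$. So if $v$ has not yet balked, then at its next edge
$$Q_v-\hat q_v\ge y_v-\varepsilon-3B\ge y_v/2,$$
because $y_v\ge8B$. By induction, $v$ never balks. ∎

### Proof of Proposition 7

Let $e$ have leader $u$ and follower $w$. If neither balks, then $\hat q_uZ_u\le\hat q_wZ_w$, so $e$ is matched with conditional probability $\hat q_uZ_u$. This quantity never exceeds $8x_e/\delta^2$. Lemma 8 therefore gives
$$\Pr[e\in M]\ge p_e-16\varepsilon^2x_e/\delta^2\ge p_e-\varepsilon x_e,\qquad\text{where }p_e=\mathbb E[\hat q_uZ_u].\tag8$$

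Fix a vertex $v$. The graph is simple, so no earlier step charges both endpoints of an arriving edge. Lemma 5(c) gives $p_e\ge x_e(1-\rho_e)$. By (5),
$$\sum_{e\text{ followed by }v}(p_e-x_e)\ge-\sigma L.$$

For the edges led by $v$, let $Z_v^*$ and $H_v^*$ be the final weight and balance. Each nominal charge is determined before its step, and $Z_v$ is a martingale. Hence $p_e=\mathbb E[\hat q_vZ_v^*]$, where $\hat q_v$ is the nominal charge at $e$. Summing,
$$\sum_{e\text{ led by }v}(p_e-x_e)=\mathbb E[Z_v^*H_v^*]\ge-2B-2\varepsilon^2/\delta.$$
The last step uses Lemma 8, $\mathbb EZ_v^*=1$, $Z_v^*\le2/\delta$ and $H_v^*\ge-1$.

Adding the two sums and using (8) shows that $v$ is matched with probability at least $x(v)-O(\sigma L)$. ∎

## 4. From vertex guarantees to colorings and edge guarantees

Say that an arrival model has *vertex loss* $f$ if, for every $\varepsilon\le1$, ε-spread inputs can be rounded so that each vertex $v$ is matched with probability at least $x(v)-f(\varepsilon)$.

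By Proposition 7, edge arrivals have vertex loss $f(\varepsilon)=A\sqrt\varepsilon(1+\ln\frac1\varepsilon)$ for a constant $A\ge1$. By Theorem 1(a), which is proved independently in Section 5, one-sided arrivals have vertex loss $f(\varepsilon)=A\sqrt\varepsilon$.

**Lemma 9.** Take either model with its function $f$. Consider $n$-vertex multigraphs with maximum degree at most $\Delta$ and multiplicities at most $\mu\le\Delta$, in which parallel edges arrive together. For any $1\le\Lambda\le\Delta$, there is an online edge coloring that uses
$$\Delta+O\big(\Delta f(\mu/\Delta)+\Lambda\log(2\Delta/\Lambda)\big)$$
colors with probability at least $1-4n\Delta e^{-\Lambda}$.

*Proof.* Put $\kappa(D)=2f(\mu/D)+2\Lambda/D$. Choose $D^*=O(\mu+\Lambda)$, with $D^*\ge\mu$, so that $\kappa(D)\le1/2$ for all $D\ge D^*$. Define
$$D_1=\Delta+\Lambda,\qquad D_{c+1}=D_c-1+\kappa(D_c),$$
and stop at the first index $T+1$ with $D_{T+1}<D^*$. Then $T\le4\Delta$.

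*The algorithm.* For each color $c\le T$, run an independent copy of the rounding algorithm with $\varepsilon=\mu/D_c$. Its input is the multigraph $G_c$ of edges left uncolored by colors $1,\dots,c-1$. A bundle of $j$ parallel edges is presented as a single edge of value $j/D_c$. If it is matched, one edge of the bundle gets color $c$. A bundle that would violate a fractional matching constraint is passed to the next color without being presented.

Each arrival goes through the colors in order, so the algorithm is online. The edges of $G_{T+1}$ are colored greedily with new colors.

*Degrees fall on schedule.* Let $\mathcal E_c$ be the event that $G_j$ has maximum degree at most $D_j$ for all $j\le c$. Both $G_c$ and $\mathcal E_c$ are determined by the coins of the earlier colors. Fix a vertex $v$, and put $r_c=D_c-\deg_{G_c}(v)$.

Condition on those coins and assume $\mathcal E_c$. Color $c$ misses $v$ with probability $p\le r_c/D_c+f(\mu/D_c)$, and
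$$r_{c+1}=r_c+\kappa(D_c)-\mathbf 1[\text{color }c\text{ misses }v].$$
Using $1+(e-1)p\le e^{2p}$ and then convexity,
$$\mathbb Ee^{-r_{c+1}}\le\exp\Big(-r_c+\frac{2(r_c-\Lambda)}{D_c}\Big)
\le\Big(1-\frac2{D_c}\Big)e^{-r_c}+\frac2{D_c}e^{-\Lambda}.$$

Since $r_1\ge\Lambda$, induction gives $\mathbb E[e^{-r_{c+1}}\mathbf 1_{\mathcal E_c}]\le e^{-\Lambda}$. Hence $\Pr[\mathcal E_c\text{ and }r_{c+1}<0]\le e^{-\Lambda}$. A union bound over $v$ and $c$ gives $\Pr[\mathcal E_{T+1}]\ge1-4n\Delta e^{-\Lambda}$.

*Counting colors.* On $\mathcal E_{T+1}$, the greedy stage uses at most $2D^*=O(\mu+\Lambda)$ colors. Also
$$T\le D_1+\sum_{c\le T}\kappa(D_c).$$
Only $O(D)$ of the numbers $D_c$ lie in any range $[D,2D]$, and they contribute $O(Df(\mu/D)+\Lambda)$ to the sum. There are $O(\log(2\Delta/\Lambda))$ dyadic ranges. The quantity $Df(\mu/D)$ grows by a factor of at least $\sqrt2$ when $D$ doubles. So the sum is $O(\Delta f(\mu/\Delta)+\Lambda\log(2\Delta/\Lambda))$. Finally, $\mu\le\Delta f(\mu/\Delta)$. ∎

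**Proof of Theorem 2.** Take $\mu=1$ and $\Lambda=5\ln n$. If $\Lambda\le\Delta$, apply Lemma 9. Otherwise the greedy algorithm uses fewer than $2\Delta\le\Delta+\Lambda$ colors. ∎

**Proof of Theorem 1(b).** Let $N=\lceil(n/\varepsilon)^2\rceil$, and replace each arriving edge $e$ by $\lceil Nx_e\rceil$ parallel copies. Apply Lemma 9 with
$$\Delta=N+n,\qquad\mu=\lceil\varepsilon N\rceil,\qquad\Lambda=\ln(4n\Delta/\varepsilon).$$
With probability at least $1-\varepsilon$, only the first $C=N(1+O(\sqrt\varepsilon\log\frac1\varepsilon))$ colors are used.

Choose one of these $C$ colors uniformly in advance, and output the edges that have a copy of that color. The output is a matching. The copies of $e$ receive distinct colors, so $\Pr[e\in M]\ge(1-\varepsilon)Nx_e/C$. ∎

## 5. The optimal rate for one-sided arrivals

We now prove Theorem 1(a). Put $\sigma=\sqrt\varepsilon$, which we may assume is below a small absolute constant. Multiply $x$ by $1-\sigma$, so that $y_i\ge\sigma$ at all times.

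### The algorithm

At step $t$, define
$$S_t=\sum_jx_{jt}(Z_j(t)-1)\ge-1,\qquad g_t=(1-S_t)_+\le2.$$
We would like to charge $x_{it}g_t$ to each offline vertex $i$. To protect its budget, we split its life into blocks and make each block repay the overdraft of the previous one.

Let $a_\ell=2^{-\ell}$ and $b_\ell=a_\ell+\sigma a_\ell^{1/4}$. Step $t$ is in *block* $\ell\ge1$ of vertex $i$ if $a_\ell<y_i(t)\le2a_\ell$. A nonempty block has $a_\ell\ge\sigma/2$, and its total value at $i$ is at most $a_\ell+\varepsilon\le2a_\ell$.

Let $U_i(t)$ be the sum of $x_{is}g_s$ over the steps $s\le t$ in the same block as $t$. If block $\ell$ ends at step $t$, its *overdraft* is
$$o_{i,\ell}=\min\{(U_i(t)-b_\ell)_+,\;a_\ell/2\}.$$
Put $o_{i,0}=0$ and $\gamma=1/(1+6\sigma)$. For $t$ in block $\ell$, charge
$$q_i(t)=\gamma\Big(1-\frac{o_{i,\ell-1}}{a_\ell}\Big)x_{it}g_t\cdot\mathbf 1\big[U_i(t)\le b_\ell+a_\ell/2\big].$$
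This is nonnegative because $o_{i,\ell-1}\le a_\ell$.

Choose at most one offline vertex, taking $i$ with probability $q_i(t)Z_i(t)$. Kill it and match it to $t$. These probabilities sum to at most $(1-S_t)_+(1+S_t)\le1$.

### Budgets

The total charge in block $\ell$ is at most
$$\gamma\Big(1-\frac{o_{i,\ell-1}}{a_\ell}\Big)(b_\ell+o_{i,\ell})\le\gamma\,(b_\ell+o_{i,\ell}-o_{i,\ell-1}).$$
The overdrafts telescope, and $\sum_{\ell\ge1}2^{-\ell/4}<6$. So the total charge through block $\ell$ is at most $\gamma(1+6\sigma-a_\ell/2)=1-\gamma a_\ell/2$. For $t$ in block $\ell$, this gives
$$Q_i(t)\ge Q_i(t+1)\ge a_\ell/4\ge y_i(t)/8\ge\sigma/8.\tag9$$
Also $q_i(t)\le2\varepsilon\le Q_i(t)/2$. So the algorithm is well defined and Lemma 6 applies.

**Lemma 10.** For $t$ in block $\ell$ of $i$, we have $\mathbb E(U_i(t)-b_\ell)_+=O(\sigma a_\ell^2)$.

*Proof.* Write $a=a_\ell$, and let sums over $s$ range over the steps of the block up to $t$. Put $W=-\sum_sx_{is}S_s$. We have $g_s=1-S_s+(S_s-1)_+$ and $\varepsilon\le\sigma a^{1/4}/2$. Therefore
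$$(U_i(t)-b_\ell)_+\le\big(W-\tfrac12\sigma a^{1/4}\big)_++\sum_sx_{is}(S_s-1)_+.\tag{10}$$
We bound both terms using $z_+\le e^{\theta z-1}/\theta$, valid for $\theta>0$.

For the first term, let $\theta=1/(32\sigma\sqrt a)$, and apply Lemma 6 with $c_j(s)=-\theta x_{is}x_{js}$. The coefficients of $j$ from any step $s$ onward have total absolute value at most $\theta\varepsilon y_j(s)$. By (9), we may take $\eta_j=8\theta\varepsilon\le\sqrt{2\sigma}/4\le1/64$. Also $\sum_jC_j\le2a\theta$. Hence
$$\mathbb Ee^{\theta W}\le\exp(1024\,\theta^2\varepsilon a)=e.$$
So the first term of (10) has mean at most $32\sigma\sqrt a\,\exp(-a^{-1/4}/64)=O(\sigma a^2)$.

For the second term, fix $s$, let $\theta=1/(1024\sigma)$, and use $c_j(s)=\theta x_{js}$. By (9), we may take $\eta_j=8\theta\varepsilon/\sigma=1/128$. Lemma 6 gives $\mathbb Ee^{\theta S_s}\le e^{\theta/2}$, so
$$\mathbb E(S_s-1)_+\le e^{-\theta/2}/\theta=O(\sigma^2)=O(\sigma a).$$
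Since $\sum_sx_{is}\le2a$, the second term also has mean $O(\sigma a^2)$. ∎

**Proof of Theorem 1(a).** By Lemma 5(b) and (9),
$$\mathbb E[Z_i(t)g_t]\ge\mathbb E[Z_i(t)(1-S_t)]\ge1-x_{it}\,\mathbb EZ_i(t)^2\ge1-8\sigma.$$
By Lemma 10 and Markov's inequality, both $\mathbb E[o_{i,\ell-1}/a_\ell]$ and $\Pr[U_i(t)>b_\ell+a_\ell/2]$ are $O(\sigma a_\ell)$. Since $Z_i(t)g_t\le8/a_\ell$,
$$\Pr[(i,t)\in M]=\mathbb E[q_i(t)Z_i(t)]\ge\gamma x_{it}\Big(1-8\sigma-\frac8{a_\ell}\,O(\sigma a_\ell)\Big)=(1-O(\sigma))\,x_{it}.\qquad∎$$

## 6. Unrestricted fractional matchings

In this section a vertex is killed only when it is matched. Each step kills at most one offline vertex, so by Lemma 5(b) the weights have nonpositive covariances. A budget may reach $0$ when its vertex has no capacity left, after which we ignore that vertex.

We need a variance bound. Suppose $Q_i\ge r>0$ always, and $i$ is dead with probability at most $m$. When $i$ is alive, $Z_i\in[1,1/r]$. Hence $Z_i^2\le(1+1/r)Z_i-\mathbf 1[i\text{ alive}]/r$. Taking expectations gives
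$$\operatorname{Var}Z_i\le m/r.\tag{11}$$

**Lemma 11.** Let $Z_1,\dots,Z_n\ge0$ be random variables on a finite probability space, with mean $1$ and nonpositive pairwise covariances. Let $0<\alpha<1$, and let $z_i,d_i\ge0$ satisfy $\sum_iz_i\le1$ and
$$d_i^2\operatorname{Var}Z_i\le4(1-\alpha)(d_i-\alpha z_i)\quad\text{for all }i.\tag{12}$$
Then there are random variables $0\le k_i\le d_iZ_i$ with $\sum_ik_i\le1$ and $\mathbb Ek_i=\alpha z_i$.

*Proof.* Put $\beta=1-\alpha$. For a set $I$ of indices, let $z(I)=\sum_{i\in I}z_i$ and
$$Y=\sum_{i\in I}d_iZ_i+\alpha(1-z(I)),\qquad b=1-\mathbb EY.$$
Summing (12) gives $\operatorname{Var}Y\le4\beta(\beta-b)$, and in particular $b\le\beta$. By Cauchy–Schwarz, as in Scarf's bound [Sc],
$$\mathbb E(1-Y)_+\le\tfrac12\Big(b+\sqrt{b^2+\operatorname{Var}Y}\Big)\le\tfrac12\big(b+(2\beta-b)\big)=\beta.$$
Thus $\mathbb E\min(1,Y)\ge\alpha$. Removing the constant term of $Y$ gives
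$$\mathbb E\min\Big(1,\sum_{i\in I}d_iZ_i\Big)\ge\alpha z(I).\tag{13}$$

Build a network with three layers of arcs:

* from the source to each outcome $\omega$, with capacity $\Pr(\omega)$;
* from $\omega$ to each index $i$, with capacity $\Pr(\omega)d_iZ_i(\omega)$;
* from $i$ to the sink, with capacity $\alpha z_i$.

By (13), every cut has capacity at least $\alpha\sum_iz_i$. So a maximum flow saturates all the sink arcs. Let $k_i(\omega)$ be the flow from $\omega$ to $i$, divided by $\Pr(\omega)$. ∎

### Proof of Theorem 3

Let
$$\alpha=0.74,\qquad\varphi(u)=0.15u^3+0.11u^4,\qquad h(u)=u-\varphi(u).$$
On $[0,1]$ we have $0.11\le h'\le1$, and $h$ maps $[0,1]$ onto $[0,\alpha]$. Define $\lambda_i(t)$ by $h(\lambda_i(t))=\alpha(1-y_i(t))$.

We maintain two invariants: every earlier edge $e$ was matched with probability $\alpha x_e$, and $Q_i(t)\ge1-\lambda_i(t)$.

At step $t$, apply Lemma 11 on the space of histories, with $z_i=x_{it}$ and $d_i=\lambda_i(t+1)-\lambda_i(t)$. Match $t$ to $i$ with conditional probability $k_i$. This corresponds to the charge $q_i=k_iQ_i\le d_i$, so both invariants persist.

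It remains to check (12) when $x_{it}>0$. Write $v=\lambda_i(t)$ and $u=\lambda_i(t+1)$. By (11), $\operatorname{Var}Z_i\le h(v)/(1-v)$. Also $d_i-\alpha z_i=\varphi(u)-\varphi(v)$. So we need
$$(u-v)^2h(v)\le1.04\,(1-v)(\varphi(u)-\varphi(v))\qquad(0\le v<u\le1).$$

Substitute $v=\tau u$ and divide by $(u-v)u^2$. The claim becomes $P(u)\ge0$, where
$$\begin{aligned}P(u)={}&1.04(1-\tau u)\big[0.15(1+\tau+\tau^2)+0.11u(1+\tau+\tau^2+\tau^3)\big]\\&-\tau(1-\tau)\big(1-0.15\tau^2u^2-0.11\tau^3u^3\big).\end{aligned}$$
For fixed $\tau\in[0,1]$ we have $P''(u)\le\tau\big(-0.2288+0.96\,\tau^2(1-\tau)\big)\le0$. So it suffices to check the two endpoints.

* $P(0)=1.156\tau^2-0.844\tau+0.156$ is positive, because its discriminant is negative.
* $P(1)=(1-\tau)p(\tau)$, where $p(\tau)=0.2704-0.7296\tau+0.2704\tau^2+0.2644\tau^3+0.11\tau^4$. Here $p(0.6)=0.0013504$, $|p'(0.6)|<0.025$, and $p''>1/2$ on $[0,1]$. Hence $p\ge0.00135-0.025^2>0$.

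This proves ratio $0.74$.

*Polynomial time.* The network in Lemma 11 may be exponentially large, but it can be replaced by sampling. First multiply $x$ by $1-\zeta$, so that $d_iZ_i/z_i=O(1/\zeta)$.

For an order $\pi$ of the offline vertices, let $k^\pi$ be the rule that gives each $i$ in turn the smaller of $d_iZ_i$ and the probability still unassigned. The left side of (13) is a polymatroid rank function whose greedy vertices are the vectors $\mathbb Ek^\pi$. So some mixture of these vectors dominates $\alpha z$.

At step $t$, simulate $\mathrm{poly}(n,1/\zeta,\log t)$ independent histories of the rules already fixed. By Hoeffding's inequality and a union bound over all $\pi$ and $i$, every empirical mean of $k_i^\pi/z_i$ is within $\zeta$ of its true mean, except with probability $\zeta/t^2$.

The empirical polymatroid then contains $(\alpha-\zeta)z$. In polynomial time [GLS], find a mixture of orders that dominates this point, and scale each coordinate down to get equality. The true means of the resulting rule lie in $[(\alpha-2\zeta)z_i,\alpha z_i]$. Bound (11) needs only upper bounds on earlier matching probabilities, so the induction continues. The total loss is $O(\zeta)$, and we rescale $\zeta$. ∎

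### Proof of Theorem 4

In the Bayesian problem, online vertex $t$ independently draws a type $j$ from an explicit finite distribution $(p_{tj})_j$. The type determines its edge weights.

We use the standard linear program [PPSW, BDPSW]. It maximizes the weight of $x\ge0$ subject to
$$\sum_ix_{itj}\le p_{tj},\qquad x_{itj}\le p_{tj}(1-s_{it}),\qquad\text{where }s_{it}=\sum_{t'<t}\sum_jx_{it'j}.$$
The matching probabilities of any online policy satisfy these constraints, because the type of $t$ is independent of the past. So it suffices to round an optimal solution with ratio $\alpha=0.7$.

Let $V(s)=0.7s+0.17s^2+0.13s^5$. We maintain matching probabilities $\alpha x$ and the bound $Q_i(t)\ge1-V(s_{it})$. For each type $j$, apply Lemma 11 with $z_i=x_{itj}/p_{tj}$ and $d_i=z_iV'(s_{it})$. Use the resulting probabilities $k_{ij}$ if type $j$ occurs.

We regard the type as part of the randomness of step $t$. The charge is then
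$$q_i=Q_i\sum_jp_{tj}k_{ij}\le V'(s_{it})\sum_jx_{itj}\le V(s_{i,t+1})-V(s_{it}),$$
by convexity of $V$. So the budget bound persists.

To check (12), write $s=s_{it}$. We have $z_i\le1-s$ and, by (11), $\operatorname{Var}Z_i\le\alpha s/(1-V(s))$. So it suffices that
$$12(0.34+0.65s^3)\big(1+0.3s+0.13(s^2+s^3+s^4)\big)-7(0.7+0.34s+0.65s^4)^2\ge0.$$
The left side equals $0.0845s^8+(1-s)J(s)$, where
$$\begin{aligned}J(s)={}&(2s^2-2.1s+0.65)+s(6.5936s^2-3.7368s+0.642)\\&+3.094s^4+1.014s^5+2.028s^6+3.042s^7.\end{aligned}$$
Both quadratics have negative discriminant, so $J>0$ on $[0,1]$. The sampling argument above, applied to each type, gives ratio $0.7-\zeta$ in polynomial time. ∎

## References

* [BDPSW] M. Braverman, M. Derakhshan, T. Pollner, A. Saberi, D. Wajc. New philosopher inequalities for online Bayesian matching, via pivotal sampling. SODA 2025; arXiv:2407.15285.
* [BMN] A. Bar-Noy, R. Motwani, J. Naor. The greedy algorithm is optimal for on-line edge coloring. *Information Processing Letters*, 1992.
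* [BSVW1] J. Blikstad, O. Svensson, R. Vintan, D. Wajc. Simple and asymptotically optimal online bipartite edge coloring. SOSA 2024; arXiv:2311.04574.
* [BSVW2] J. Blikstad, O. Svensson, R. Vintan, D. Wajc. Online edge coloring is (nearly) as easy as offline. STOC 2024; arXiv:2402.18339.
* [CPW] I. R. Cohen, B. Peng, D. Wajc. Tight bounds for online edge coloring. FOCS 2019; arXiv:1904.09222.
* [CW] I. R. Cohen, D. Wajc. Randomized online matching in regular graphs. SODA 2018.
* [GLS] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
* [HLRV] D. G. Harris, G. Z. Li, N. Raju, R. Valieva. The Dirichlet Mechanism for rounding with strong negative correlation, with applications. arXiv:2605.25078.
* [NSW] J. Naor, A. Srinivasan, D. Wajc. Online dependent rounding schemes for bipartite matchings, with applications. SODA 2025; arXiv:2301.08680.
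* [PPSW] C. Papadimitriou, T. Pollner, A. Saberi, D. Wajc. Online stochastic max-weight bipartite matching: beyond prophet inequalities. EC 2021.
* [Sc] H. Scarf. A min-max solution of an inventory problem. In *Studies in the Mathematical Theory of Inventory and Production*, 1958.
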